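# The Strauss conjecture on Kerr black holes: critical blow-up and exact asymptotics of the lifespan

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the order of the lifespan $T_\varepsilon$ of solutions of $-\Box_g u=|u|^p$ with radiating data $\varepsilon(u_0,u_1)$, on every subextremal Kerr exterior and for every $p>1$. At the critical power $p=1+\sqrt2$ the solutions blow up, and $\varepsilon^{p(p-1)}\log T_\varepsilon$ converges. The limit is the blow-up time of an explicit conformally invariant flow on the sphere at null infinity. This asymptotic law appears to be new even in Minkowski space. We also prove the blow-up half of the Strauss conjecture, including the critical power, on nonstationary long-range asymptotically flat spacetimes of any dimension.

## 1. Introduction

Write $P=-\Box_g$, so that $P=\partial_t^2-\Delta$ in flat space. We study
$$Pu=|u|^p,\qquad (u,\partial_tu)|_{t=0}=\varepsilon(u_0,u_1),\tag{1.1}$$
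for fixed $u_0,u_1\in C_c^\infty$ as $\varepsilon\to0$. In $n$ space dimensions put
$$\nu=\tfrac{n-1}2,\qquad p'=\tfrac p{p-1},\qquad \gamma=2p'-1-\nu p .$$
The Strauss exponent $p_S(n)>1$ is the root of $\gamma=0$. We write $q=p_S(3)=1+\sqrt2$, so that $q=2+1/q$.

### 1.1. Previous results

**Minkowski space.** The exponent $p_S(n)$ separates blow-up from global existence, and blow-up occurs at $p_S(n)$ itself [J, Si, Sch, GLS, YZ, Z2]. For $n=3$ the order of the lifespan was found in [Ld, Z1]. At $p=q$ the known result is $c\le\varepsilon^{p(p-1)}\log T_\varepsilon\le C$. See [TW] for the critical upper bound in higher dimensions.

**Existence on black holes.** Global existence for $p>q$ was proved for $|a|\ll M$ in [LMSTW], and under a local energy hypothesis in [MW]. Under such a hypothesis, [W] and [DFW] give the Minkowskian lower bound on $T_\varepsilon$ for $2\le p<q$. For $p=q$ they give $\log T_\varepsilon\gtrsim\varepsilon^{-2\sqrt2}$, whereas the expected exponent is $p(p-1)=2+\sqrt2$.

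**Blow-up on black holes.** On Schwarzschild, blow-up is known for $p<q$ [CG, LLM, LZ]. Liu and Wang [LW2] treated Kerr and certain other asymptotically flat spacetimes for $p<p_S(n)$. Their data change with $\varepsilon$ and are supported at a distance from the black hole that tends to infinity.

Critical blow-up is known for special product metrics and exterior domains [WY, LW1, SW, LLWW]. To my knowledge it was open on every black hole spacetime, as was blow-up for the fixed-profile problem (1.1) on rotating Kerr.

### 1.2. The lifespan on Kerr

Consider the Kerr exterior $r>r_+$ with $|a|<M$, in Boyer–Lindquist coordinates, and let $u_0,u_1\in C_c^\infty(\{r>r_+\})$. Let $T_\varepsilon$ be the maximal existence time of the $H^2\times H^1$ solution of (1.1). Let $\phi$ solve $P\phi=0$ with data $(u_0,u_1)$. Put $\tau=t-r^*$, where $dr^*=(r^2+a^2)\,dr/\Delta$ and $\Delta=r^2-2Mr+a^2$. The radiation field of $\phi$ is
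$$F(\tau,\omega)=\lim_{r\to\infty}r\phi .$$
For $p=q$, consider the following flow on $\mathbb S^2$:
$$\partial_sY=(KY)^p,\qquad Y(0,\omega)=\int_{\mathbb R}|F(\tau,\omega)|^p\,d\tau,\qquad KY(\omega)=\frac1{4\pi}\int_{\mathbb S^2}\frac{Y(\omega')\,d\omega'}{(1-\omega\cdot\omega')^{3-p}} .\tag{1.2}$$
If $F\not\equiv0$, it has a maximal existence time $s_*\in(0,\infty)$.

**Theorem 1.** *Let $|a|<M$, or $a=M=0$, and let $\varepsilon>0$ be small.*

*(a) If $p>1+\sqrt2$, then $T_\varepsilon=\infty$.*

*(b) If $1<p<1+\sqrt2$ and $F\not\equiv0$, then*
$$c\,\varepsilon^{-\frac{p(p-1)}{1+2p-p^2}}\le T_\varepsilon\le C\,\varepsilon^{-\frac{p(p-1)}{1+2p-p^2}} .$$

*(c) If $p=1+\sqrt2$ and $F\not\equiv0$, then*
$$\lim_{\varepsilon\to0}\ \varepsilon^{p(p-1)}\log T_\varepsilon=s_* .$$

Part (c) is the main result. In (b), the upper bound is new for $a\ne0$, and the lower bound is new on black holes for $p<2$. Part (a) is essentially contained in [MW] combined with [DRS]; it is included because it follows from the same estimate.

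There is no sign condition on the data. The hypothesis $F\not\equiv0$ fails only if the linear wave never leaves the smallest region $\{r\le R\}$ containing its data (Lemma 3.5). It holds, for example, if $0\le u_1\not\equiv0$, by the late-time asymptotics in [Hi, AAG]. For $a=0$ and radial data, (1.2) is an ODE and
$$s_*=\frac{\|F\|_{L^p(\mathbb R)}^{-p(p-1)}}{(p-1)\,(2^{p-3}p)^p}.$$

### 1.3. General asymptotically flat spacetimes

Let $n\ge2$ and $E=\{(t,x):t>0,\ r=|x|>R_0\}$, with $R_0$ large. Write $b\in\mathcal S^k$ if $\partial^\alpha b=O(r^{k-|\alpha|})$ for all spacetime derivatives. We assume only that, for some $0<\delta<1$,
$$g-g_{\rm Mink}\in\mathcal S^{-\delta}\quad\text{on }E.\tag{H}$$

A *retarded time* is a function $\tau=t-r-f(x)$, with $f\in\mathcal S^{1-\delta}$, whose zero set is null for large $r$. A function $\phi$ *has radiation field* $F$ if $r^\nu\phi\to F(\tau,\omega)$ locally uniformly as $r\to\infty$. By Lemma 2.1, retarded times exist, and the hypotheses below do not depend on which one is used.

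In one case we need a mild condition on the rest of the spacetime.

**(I)** The region $E$ lies in a Lorentzian manifold $\mathcal M$ to which $t$ extends smoothly. The solutions are defined on $\mathcal M\cap\{t<T_\varepsilon\}$ and are supported in a fixed closed set $\Sigma$. On $\mathcal K=\Sigma\setminus\{r>3R_0\}$, the functions $Pt$ and $\langle dt,dt\rangle$ are bounded. For some $t_0$, the sets $\mathcal K\cap\{t_0\le t\le T\}$ are compact and have volume $O(T)$.

**Theorem 2.** *Assume (H) and $1<p\le p_S(n)$. Let $\phi$ be a smooth solution of $P\phi=0$ in $E$ with a radiation field $F$ such that*
$$F(\tau_1,\omega)<F(\tau_2,\omega)\quad\text{for some }\omega\text{ and some }\tau_1<\tau_2.\tag{1.3}$$
*Let $u_\varepsilon\in L^p_{\rm loc}$ satisfy $Pu_\varepsilon\ge|u_\varepsilon|^p$ in distributions for $t<T_\varepsilon$, and vanish on a fixed set $\{\tau\le-B,\ r\ge B\}$. Suppose that $T_\varepsilon\to\infty$ and $u_\varepsilon/\varepsilon\to\phi$ in $L^1_{\rm loc}(E)$. If $p=p_S(n)$ and $n\le3$, assume (I). Then, for small $\varepsilon$,*
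$$T_\varepsilon\le C\varepsilon^{-p/\gamma}\quad\text{if }p<p_S(n),\qquad T_\varepsilon\le\exp\big(C\varepsilon^{-p(p-1)}\big)\quad\text{if }p=p_S(n).$$

For solutions of (1.1), the hypotheses on $u_\varepsilon$ express local well-posedness and finite speed of propagation. If $F\not\equiv0$, then (1.3) holds for $\phi$ or for $-\phi$.

No stationarity, symmetry or local energy decay is assumed. For $n\ge4$ nothing is assumed about the interior, so arbitrary obstacles, boundary conditions and horizons are allowed. For $n=3$, condition (I) cannot be dropped (Remark 3.4). It holds on Kerr for all $|a|\le M$.

### 1.4. Method

A wave in the shell $t-r\sim\rho$ acts as a source at all larger scales. At the critical power these contributions accumulate logarithmically. Proposition 3.2 expresses this as an inequality valid for weak supersolutions. The flow (1.2) is the corresponding exact law. It plays the role of the John–Hörmander asymptotic equation for quasilinear waves [Hö].

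I use several known ideas:

- the test function method [MP, ISW];
- classical progressing wave expansions;
- the combination of local energy and trace estimates in [LMSTW, MW, W];
- Ye's reflection argument for the Yamabe flow [Ye], in the integral form of [Li].

The external PDE results used, apart from standard local theory, are (3.6), (4.1) and (4.2).

Throughout, $\chi$ is a smooth nonincreasing function, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Replacing it by a high power, we arrange that $|\chi'|+|\chi''|\lesssim\chi^{1/p}$. We put $\chi_R=\chi(r/R)$, and $\Omega$ denotes the rotation fields.

## 2. Null cones and positive test waves

**Lemma 2.1.** *Under (H), retarded times $t-r-f$ exist. Suppose that $\tilde f(x)\in\mathcal S^{1-\delta}$, and that the squared length of $d(t-r-\tilde f)$, restricted to $t=r+\tilde f$, lies in $\mathcal S^{-2}$. Then $\tilde f-f$ converges uniformly as $r\to\infty$. There are retarded times $t-r-\tilde f$ for which the limit is everywhere as large as we wish.*

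*Proof.* Put $s=\log r$ and $f=rz(s,\omega)$. The null condition reads
$$(1+z+z_s)^2+|\nabla_\omega z|^2=1+O(e^{-\delta s}).$$
For small $(z,\nabla z)$, the implicit function theorem turns it into
$$z_s+z=\sqrt{1-|\nabla z|^2}-1+\mathcal R(s,\omega,z,\nabla z),$$
where $\mathcal R$ and all its derivatives are $O(e^{-\delta s})$. While $\|z\|_{C^2}$ is small, the standard energy estimate for scalar first-order equations gives
$$\tfrac d{ds}\|z\|_{H^k}\le-\|z\|_{H^k}+C_k\big(\|z\|_{C^2}+e^{-\delta s}\big)\|z\|_{H^k}+C_ke^{-\delta s}.$$
Start at a large $s_0$ with a constant value of size $O(e^{-\delta s_0})$. Since $\delta<1$, a bootstrap for one large $k$ gives a global solution. Gronwall's inequality then gives $\|z\|_{H^k}\lesssim_ke^{-\delta s}$ for all $k$. The equation controls the $s$-derivatives, so $f\in\mathcal S^{1-\delta}$.

The difference $y=\tilde f-f$ satisfies a linear equation
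$$y_s=b\cdot\nabla y+cy+e,$$
where $b,c,e$ and their derivatives are $O(e^{-\delta s})$. Hence $y$ is bounded in $C^1(\mathbb S^{n-1})$ and converges. If both cones are null, then $e=0$. Given $A$, start the second cone with $y=A$ at a sufficiently large $s_0$. Then $y\ge A/2$ from then on. ∎

Changing the retarded time therefore only translates $F$ by a continuous function of $\omega$. In the proof of Theorem 2 we may thus assume that $\tau_2<0$ in (1.3).

For large $r$ we replace $t$ by $t-f(x)$. This preserves (H), and changes $T_\varepsilon$ by at most a factor $2$ on the support of the solution. Now $\tau=t-r$. Since $\langle d\tau,d\tau\rangle\in\mathcal S^{-\delta}$ vanishes at $\tau=0$,
$$\langle d\tau,d\tau\rangle=\tau c_0,\qquad c_0\in\mathcal S^{-1-\delta}\quad\text{in }|\tau|\le r/2.\tag{2.1}$$

**Lemma 2.2.** *Let $h=1_{\tau<0}\sum_{k=3}^{k_1}\tau^kh_k(\omega)$, with $h_k$ smooth. For large $r$ and $\tau\ge-B-1$ there is a $C^2$ solution of $P\psi=0$ that vanishes for $\tau\ge0$ and satisfies*
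$$\psi=r^{-\nu}\big(h+O(|\tau|^3r^{-\delta})\big),\qquad d\psi=r^{-\nu}\big(\partial_\tau h\,d\tau+O(r^{-\delta})\big).$$

*Proof.* It suffices to treat one monomial. By (2.1),
$$P(\tau^kb)=k\tau^{k-1}\mathcal T_kb+\tau^kPb,\qquad \mathcal T_kb=-2\langle d\tau,db\rangle+\big(P\tau-(k-1)c_0\big)b .$$
The operator $\mathcal T_k$ is tangent to $\{\tau=0\}$. On that cone, with $b=r^{-\nu}\beta$ and $s=\log r$,
$$\mathcal T_kb=2r^{-\nu-1}(1+c_1)\big(\partial_s\beta+c_2\cdot\nabla_\omega\beta+c_3\beta\big),$$
where the $c_i$ and their derivatives are $O(e^{-\delta s})$. We integrate along characteristics from $s=\infty$ and extend the result independently of $t$. This gives:

- a function $b_0\in r^{-\nu}h_k+\mathcal S^{-\nu-\delta}$ with $\mathcal T_kb_0=0$ on the cone;
- for each $l$ and each $e\in\mathcal S^{-\nu-1-i}$ with $i\ge1$, a function $b\in\mathcal S^{-\nu-i}$ with $\mathcal T_lb=e$ on the cone.

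A symbol of order $l$ that vanishes on the cone lies in $\tau\mathcal S^{l-1}$. By induction we obtain $b_i\in\mathcal S^{-\nu-i}$ such that
$$\psi_1=1_{\tau<0}\sum_{i=0}^J\tau^{k+i}b_i\quad\text{satisfies}\quad P\psi_1\in1_{\tau<0}\,\tau^{k+J}\mathcal S^{-\nu-2-J}.$$
Take $J>n+2$. Let $e$ be $P\psi_1$ times a cutoff in $\tau$, equal to $1$ for $\tau\ge-B-1$ and to $0$ for $\tau\le-B-2$. Then $\|e(t)\|_{H^J}\lesssim t^{-J-2}$.

Using a cutoff in $r/t$, make $g$ flat outside a conic neighbourhood of $r=t$. All derivatives of the new metric are $O(t^{-1-\delta})$. By the energy estimate we can solve $P\psi_2=-e$ backwards from $t=\infty$, with $\|\partial\psi_2(t)\|_{H^J}\lesssim t^{-J-1}$.

Since $\{\tau=0\}$ is null, $\psi_2$ vanishes for $\tau\ge0$. Sobolev embedding and Taylor's formula give $|\psi_2|\lesssim|\tau|^3t^{-J}$ and $|\partial\psi_2|\lesssim t^{-J}$. Take $\psi=\psi_1+\psi_2$. ∎

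## 3. Blow-up

Write $u=u_\varepsilon$ and $T=T_\varepsilon$. Call a scale $\rho$ *admissible* if $\rho_0\le\rho\le cT$, where $\rho_0$ is large and $c$ is small. Constants do not depend on $u$ or $T$. Unmarked integrals use the volume form of $g$. Put
$$\sigma=n+1-2p',\qquad D_\rho=\{\rho\le r\le2\rho,\ |\tau|\le\rho/2\},\qquad m(\rho)=\rho^{-\sigma}\int_{D_\rho}|u|^p .$$

Let $0\le\zeta\le1$ be smooth, with $\operatorname{supp}\zeta\cap\operatorname{supp}u$ compact. Testing with $\zeta^{2p'}$ and applying Hölder's inequality gives
$$\int|u|^p\zeta^{2p'}\lesssim\int_{\operatorname{supp}u}\big(|P\zeta|+|\langle d\zeta,d\zeta\rangle|\big)^{p'}.\tag{3.1}$$

### 3.1. Persistence of the radiation

**Proposition 3.1.** *For small $\varepsilon$ and all admissible $R$, we have $c\,\varepsilon^pR^\gamma\le m(R)\le C$.*

*Proof.* The upper bound is (3.1), with a cutoff at scale $R$ that equals $1$ on $D_R$.

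By (1.3) there is $0\le h^0\in C_c^\infty(\{\tau<0\})$ with $\iint F\,\partial_\tau h^0\,d\tau\,d\omega<0$. Add a small positive constant to $h^0/|\tau|^3$, and approximate the result in $C^1$ by polynomials in $\tau$. This produces $h$ as in Lemma 2.2 with
$$h\ge c|\tau|^3\ \text{ on }[-B-1,0],\qquad \iint F\,\partial_\tau h\,d\tau\,d\omega<0 .$$
The corresponding $\psi$ is nonnegative for $r\ge R_2$, where $R_2$ does not depend on $\varepsilon$.

Let $Q_u(R)=\int u\,[P,\chi_R]\psi$. For $R\ge R_2$,
$$Q_u(R)-Q_u(R_2)=\int u\,P\big((\chi_R-\chi_{R_2})\psi\big)\ge0 .$$
The same identity shows that $Q_\phi$ is constant. By Lemma 2.2,
$$[P,\chi_R]\psi=2R^{-1}r^{-\nu}\big(\chi'(r/R)\,\partial_\tau h+O(R^{-\delta})\big),$$
and this function is supported in $R\le r\le2R$, $\tau\le0$. Letting $R\to\infty$ gives $Q_\phi=-2\iint F\,\partial_\tau h>0$.

Since $Q_u(R_2)/\varepsilon\to Q_\phi$, we get
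$$c\,\varepsilon\le Q_u(R)\lesssim R^{-1-\nu}\int_{D_R\cap\{-B\le\tau\le0\}}|u|\lesssim R^{-1-\nu+n/p'}\big(R^\sigma m(R)\big)^{1/p}=\big(R^{-\gamma}m(R)\big)^{1/p}.\qquad∎$$

If $p<p_S(n)$, then $\gamma>0$, and Theorem 2 follows by taking $R=cT$.

### 3.2. Accumulation across scales

Now let $p=p_S(n)$. Then
$$\sigma=n-\nu p=\nu-1/p>0,\qquad\text{and }\sigma\ge1\text{ if }n\ge4 .$$
In particular $p'<n$. Decrease $\delta$ so that $p'(1+\delta)<n$. Write $m_j=m(2^j)$.

**Proposition 3.2.** *Assume $n\ge4$ or (I). If $2^k$ is admissible, then*
$$\sum_{\rho_0\le2^j\le2^{k-2}}\big(m_j-Cj^{-1/(p-1)}\big)_+^p\le C\,m_k .\tag{3.2}$$

*Proof.* **Step 1: a bound up to the interior.** Let $\zeta_0(r)$ equal $1$ for $r\ge3R_0$, and vanish for $r\le2R_0$ and outside $E$. Let $\mathcal U$ be $\operatorname{supp}u$ if $n\le3$, and $\operatorname{supp}u\cap\{r\ge3R_0\}$ if $n\ge4$. Outside $E$ we read $r$ as $R_0$. Take $t_0$ large. Then
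$$\int_{\mathcal U\cap\{t_0\le t\le C\rho\}}\big(\rho^{-1}r^{-1-\delta}\big)^{p'}\lesssim\rho^{\sigma-\delta p'}.\tag{3.3}$$

For a bump function $\beta$ we have $|P\beta(t/\rho)|\lesssim\rho^{-2}+\rho^{-1}r^{-1-\delta}$. Apply (3.1) with $\zeta=\beta(t/\rho)$ if $n\le3$, and with $\zeta=\beta(t/\rho)\zeta_0$ if $n\ge4$. In the second case, the region where $\zeta_0$ varies contributes $O(\rho)=O(\rho^\sigma)$. Summing over dyadic times gives
$$\int_{\mathcal U\cap\{2t_0\le t\le6\rho\}}|u|^p\lesssim\rho^\sigma .\tag{3.4}$$

**Step 2: the test function.** The function
$$\Psi(t,x)=\int_{\mathbb S^{n-1}}\chi(t-x\cdot\theta)\,d\theta\ \ge0$$
solves the flat wave equation. It vanishes for $\tau\ge2$, is bounded below on $D_1$, and satisfies $|\partial\Psi|\lesssim\Psi^{1/p}$. For $r\ge4$ and $|\tau|\le2$,
$$\Psi=c_nr^{-\nu}\int_0^4\chi(\tau+y)\,y^{\nu-1}(2-y/r)^{\nu-1}\,dy .\tag{3.5}$$
Thus $r^\nu\Psi$ is a smooth function of $(\tau,1/r)$ there.

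Let $\rho=2^j$, $R=2^k\ge4\rho$ and $\Psi_\rho=\Psi(\cdot/\rho)$. Define
$$\tilde\Psi=\begin{cases}\zeta_0\Psi_\rho+(1-\zeta_0)\Psi(t/\rho,0),&n\le3,\\[2pt] \zeta_\rho\Psi_\rho,\quad\text{where }\zeta_\rho=\chi\big(4-4\log r/\log\rho\big),&n\ge4,\end{cases}$$
and put $\Theta=\big(1-\chi(t/2t_0)\big)\chi_R\tilde\Psi\ge0$. Then
$$c\rho^\sigma m(\rho)\le\int|u|^p\Theta\le\int|u|\,|P\Theta| .$$

**Step 3: the five contributions to $\int|u||P\Theta|$.**

(i) Derivatives of the cutoff at $t\sim t_0$ contribute $O(1)$, by (3.4).

(ii) For $r\le4\rho$ we have $|P\Psi_\rho|\lesssim\rho^{-1}r^{-1-\delta}$. If $n\le3$, the same bound holds for $P\tilde\Psi$, by (I). By (3.3) and (3.4), these terms contribute $O(\rho^{\sigma-\delta})$.

(iii) If $n\ge4$, there is also the term $[P,\zeta_\rho]\Psi_\rho$. It is supported in $r\le\rho$, and on $\operatorname{supp}u$ it is $O\big(\Theta^{1/p}r^{-2}/\log\rho\big)$. By Young's inequality it contributes at most
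$$\tfrac12\int|u|^p\Theta+\frac{C\rho}{(\log\rho)^{p'}}\int_1^\rho r^{\sigma-2}\,dr\le\tfrac12\int|u|^p\Theta+C\rho^\sigma(\log\rho)^{-1/(p-1)} .$$

(iv) For $r\ge4\rho$, only the region $|\tau|\le2\rho$ matters. There (H), (2.1) and (3.5) give
$$|P\Psi_\rho|\lesssim(\rho/r)^\nu\rho^{-1}r^{-1-\delta}.$$
Since $m(\lambda)\le C$, the part $\lambda\le r\le2\lambda$ contributes at most
$$C(\rho/\lambda)^\nu\rho^{-1}\lambda^{-1-\delta}(\rho\lambda^n)^{1/p'}\lambda^{\sigma/p}=C\rho^\sigma\lambda^{-\delta}.$$
The sum over dyadic $\lambda\ge4\rho$ is $O(\rho^{\sigma-\delta})$.

(v) Finally, $|[P,\chi_R]\Psi_\rho|\lesssim\rho^{\nu-1}R^{-1-\nu}$. This contributes at most $C\rho^{\nu-1}\int_{-2\rho}^{2\rho}H\,d\tau$, where
$$H(\tau)=R^{-1-\nu}\int_R^{2R}\!\!\int_{\mathbb S^{n-1}}|u(\tau+r,r\omega)|\,r^{n-1}\,d\omega\,dr .$$
By Hölder's inequality, $\int_{|\tau|\le R/2}H^p\,d\tau\lesssim m(R)$.

**Step 4: summation.** Dividing by $\rho^\sigma=\rho^{\nu-1/p}$, we obtain
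$$m_j\le Cj^{-1/(p-1)}+C\,2^{j/p}\,2^{-j}\int_{|\tau|\le2^{j+1}}H\,d\tau .$$
By Hardy's inequality, the $p$-th powers of the last terms sum to at most $C\int H^p\lesssim m_k$. ∎

**Corollary 3.3.** *Let $0<\mu\le1$, and suppose $m_k\ge\mu$ for all admissible $2^k$ with $k\ge k_1$. Then $\log_2T\le k_1+C\mu^{1-p}$.*

*Proof.* For $j\ge k_1+C\mu^{1-p}$, the subtracted term in (3.2) is at most $m_j/2$. Suppose that $m_j\ge\lambda$ from such an index $k'$ on. Then (3.2) gives $m_k\ge2\lambda$ for all admissible $k\ge k'+2+C\lambda^{1-p}$.

Apply this with $\lambda=\mu,2\mu,4\mu,\dots$. After $O(1+\log(1/\mu))$ steps, which use $O(\mu^{1-p})$ indices in total, we contradict $m_k\le C$. So the admissible indices must run out first. ∎

Proposition 3.1 allows the choice $\mu=c\varepsilon^p$. This completes the proof of Theorem 2.

**Remark 3.4.** Condition (I) cannot be dropped when $n=3$ and $p=q$. Take the flat metric on $r>1$, let $v=t+r$, and let $0\ne F\in C_c^\infty(0,1)$. Consider
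$$W(\tau,v)=\varepsilon F(\tau)-\frac14\int_v^\infty\!\!\int_0^\tau\Big(\frac{v'-\tau'}2\Big)^{1-p}|W(\tau',v')|^p\,d\tau'\,dv',$$
with $W=0$ for $\tau\le0$. We have $p(2-p)=-1$ and $\int_v^\infty v'^{-1}(v'-v)^{2-p}\,dv'=Cv^{2-p}$. So for small $\varepsilon$ the right side is a contraction on the set $|W-\varepsilon F|\le C\varepsilon^pv^{2-p}$. The global solutions $u_\varepsilon=W/r$ satisfy every other hypothesis of Theorem 2.

### 3.3. Application to Kerr

Choose $r_1>r_+$ below both the support of the data and the trapping region. Let $\ell(r)\le0$ vanish for $r\ge r_1$, with
$$\ell'=2Mr\,\chi_1(r)/\Delta,$$
where $0\le\chi_1\le1$ equals $1$ near $r_+$. Put $t_\pm=t\pm\ell$. Both functions have spacelike level sets. The function $t_+$ is regular across the future horizon, and $t_-$ is regular across the past horizon.

We verify (I) with the function $t_-$, taking $\mathcal M=\{t>0,\ r>r_+\}$ and letting $\Sigma$ be the causal future of the support of the data.

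- By stationarity and regularity, $Pt_-$ and $\langle dt_-,dt_-\rangle$ are bounded.
- Since $\ell\to-\infty$ at $r_+$, the sets $\mathcal K\cap\{1\le t_-\le T\}$ are compact. Their volume is $O(T)$.
- Since $t_-\ge t$, the solution exists on $\{t_-<T_\varepsilon\}$.

This works for all $|a|\le M$. The squared length of $d(t-r^*)$ is $a^2\sin^2\theta/(r^2+a^2\cos^2\theta)\in\mathcal S^{-2}$. By Lemma 2.1, $t-r^*$ differs from a retarded time by a function that converges at infinity. The function $t-\int r^2\,dr/\Delta$ has causal gradient, which gives the support condition.

From now on $|a|<M$. Let $\tau=t-r^*$ for $r\ge R_0$, and $\tau=t_+$ for $r<R_0$. Price's law [Hi, Theorem 1.2] (see also [AAG]) gives, in coordinates regular at the future horizon,
$$|\partial^\alpha\Omega^\beta\phi|\lesssim r^{-1}\langle\tau\rangle^{-2},\qquad \Omega^\beta(r\phi)\to\Omega^\beta F\ \text{ locally uniformly}.\tag{3.6}$$
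Thus $F\to0$ as $\tau\to\pm\infty$, and $F\not\equiv0$ implies (1.3). Theorem 2 now gives the upper bound in Theorem 1(b), and blow-up for $p=q$.

**Lemma 3.5.** *If the data are supported in $r\le R$ and $F\equiv0$, then $\phi=0$ for $r>R$, $t\ge0$.*

*Proof.* For $\lambda>0$ and $r>R$, expand $\sqrt{r^2+a^2}\int_0^\infty e^{-\lambda t}\phi\,dt$ in joint eigenfunctions of $\partial_\varphi$ and the self-adjoint operator $\Delta_{\mathbb S^2}+a^2\lambda^2\sin^2\theta$. By Carter's separation, each coefficient solves $y''=(\lambda^2+O(r^{-2}))y$ in the variable $r^*$.

By (3.6) and $F\equiv0$, we have $y=o(e^{-\lambda r^*})$. The equation has a basis of solutions asymptotic to $e^{\pm\lambda r^*}$, so $y=0$. The Laplace transform is injective, which finishes the proof. ∎

## 4. An endpoint linear estimate on Kerr

In §§4 and 6 we use coordinates $(t,x=r\omega)$ that are regular on $r\ge r_+$ and agree with Boyer–Lindquist coordinates for $r\ge r_1$. The letter $t$ now denotes $t_+$. It is at most the Boyer–Lindquist time, so existence for $t\le T$ implies $T_\varepsilon\ge T$.

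Norms are taken over $[0,T]$, where $1\le T\le\infty$. We write $P^{-1}G$ for the solution with zero data.

### 4.1. Two known estimates

The first is due to Dafermos, Rodnianski and Shlapentokh-Rothman [DRS, Theorems 3.1 and 3.2]. For $w=P^{-1}G$ and $\kappa>0$,
$$\|\partial\partial^{\le1}w\|_{L^\infty L^2}+\big\|r^{-\frac12-\kappa}\big(r^{-1}w,\ \partial w,\ \partial\partial_rw,\ 1_{r\ge R_0}\partial^2w\big)\big\|_{L^2L^2}\lesssim\|\partial^{\le1}G\|_{L^1L^2}.\tag{4.1}$$
Their estimate does not degenerate at trapping for the Boyer–Lindquist derivative $\partial_r$. It is stated for homogeneous solutions, and (4.1) follows by Duhamel's formula. Their slices differ from ours only for bounded $r$, which is handled by finite-time energy estimates.

For the second, fix a large $R_1=2^{j_0+1}$. Let $\tilde g$ be a stationary metric on $\mathbb R^{1+3}$, obtained with a cutoff, which equals $g$ for $r\ge R_1/2$ and is flat for $r\le R_1/4$. Put
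$$\|v\|_{LE}=\sup_j2^{-j/2}\|v\|_{L^2(\langle r\rangle\sim2^j)},\qquad \|H\|_{LE^*}=\sum_j2^{j/2}\|H\|_{L^2(\langle r\rangle\sim2^j)},$$
and $\mathcal L=L^\infty L^2\cap LE$. The local energy estimate for small perturbations of the flat metric ([MS]; see [W, §5.3]) states that $v=\tilde P^{-1}H$ satisfies
$$\|\partial v\|_{\mathcal L}+\|\langle r\rangle^{-1}v\|_{LE}\lesssim\|H\|_{L^1L^2+LE^*}.\tag{4.2}$$
It also holds backwards in time. The operator $\tilde P$ is symmetric for its volume form, whose density is a multiplier on $\dot H^1$. Duality therefore gives
$$\|v\|_{\mathcal L}\lesssim\min\big(\|H\|_{L^1\dot H^{-1}},\ \|\langle r\rangle H\|_{LE^*}\big).\tag{4.3}$$

### 4.2. The estimate

Let $A_{j_0}=\{r_+\le r<R_1\}$, and let $A_j=\{2^j\le r<2^{j+1}\}$ for $j>j_0$. Put
$$[u](t,r)=\|ru(t,r\,\cdot)\|_{H^1(\mathbb S^2)}.$$
Define $q_1>2$ by $\frac1{q_1}=\frac16+\frac2{3q}$. Fix a finite $q_2\ge q_1$ with $\frac{p-1}{q_2}+\frac1{q_1}\le\frac12$. Set
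$$a_j[u](t)=\|[u]\|_{L^q(A_j,dr)}+\|[\partial u]\|_{L^2(A_j,dr)}\quad(j>j_0),$$
$$a_{j_0}[u](t)=\|u\|_{L^{q_2}(A_{j_0})}+\|\partial u\|_{L^{q_1}(A_{j_0})}.$$
The solution norm is
$$\|u\|_X=\|\partial\partial^{\le1}u\|_{L^\infty L^2}+\sup_j\big(2^{-j/q}\|a_j[u]\|_{L^q_t}+\|a_j[u]\|_{L^\infty_t}\big).$$
With $Z=(\partial,\Omega)$, the source norms are
$$\|G\|_{N_1}=\|Z^{\le1}G\|_{L^1L^2},\qquad \|G\|_{N_2}=\big\|(2^{j/q}\beta_j[G])_{j>j_0}\big\|_{\ell^q},$$
where
$$\beta_j[G]=\int\!\!\int_{2^j}^{2^{j+1}}\|rG\|_{W^{1,3/2}(\mathbb S^2)}\,dr\,dt .$$
Put $\|G\|_N=\|G\|_{N_1}+\|G\|_{N_2}$. The $\ell^q$ summation is what yields the sharp critical lifespan.

**Proposition 4.1.** *(a) $\|P^{-1}G\|_X\lesssim\|G\|_N$, uniformly in $T$.*

*(b) Let $T=\infty$ and $0<\eta<1/10$. Suppose that $G=G'+G''$ in $r\ge R_1$, where $G''$ is supported in $|\tau|\le2\eta r$ and $\int G''\,dt=0$ for every $x$. Then, for some $c>0$,*
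$$\|P^{-1}G\|_X\lesssim\|G\|_{N_1}+\|G'\|_{N_2}+\eta^c\|G''\|_{N_2}.$$

*Proof.* Let $w=P^{-1}G$.

**The near region.** By (4.1), $\|\partial^{\le1}\partial_r^{\le1}w\|_{L^2(A_{j_0})}$ is bounded in $L^2_t\cap L^\infty_t$. This quantity controls $\sup_r\|w\|_{H^1(\mathbb S^2)}$, and hence $\|w\|_{L^{q_2}(A_{j_0})}$. Also,
$$\|\partial w\|_{L^{q_1}}\le\|\partial w\|_{L^2}^{2/q}\|\partial w\|_{L^6}^{1-2/q}.$$
These two facts bound $a_{j_0}[w]$ in $L^q_t\cap L^\infty_t$. (If $M=0$, the near region is a ball, and one uses $w\in L^2_tH^2_{\rm loc}$ instead.)

**Reduction in the far region.** Let $\zeta=1-\chi_{R_1/2}$ and $v=\zeta\Omega^\alpha w$, with $|\alpha|\le1$. The Kerr metric differs from a spherically symmetric metric by $\mathcal S^{-2}$. Therefore
$$\tilde Pv=\zeta\Omega^\alpha G+\mathcal C,\qquad |\mathcal C|\lesssim1_{r\ge R_1/2}\,r^{-2}\big(|\partial^2w|+|\partial w|+r^{-1}|w|\big).$$
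By (4.1), $\|r^{3/2-\kappa}\mathcal C\|_{L^2L^2}\lesssim\|G\|_{N_1}$. So (4.2) bounds $\|\partial v\|_{\mathcal L}$. Interpolating between $L^2_t$ and $L^\infty_t$ then controls the term $[\partial w]$ in $a_j$.

It remains to bound $\|rv\|_{L^2(\mathbb S^2)}$ in $L^q(\mu)$. Here $\mu$ is either $2^{-j}dt\,dr$ on $A_j$, or $dr$ at a fixed time.

**An interpolation principle.** Suppose that functions $v_k$, $k\in\mathbb Z$, satisfy
$$\|v_k\|_{\mathcal L}+2^k\|\partial v_k\|_{\mathcal L}\lesssim J_k .\tag{4.4}$$
Put $\Phi_k=\|rv_k\|_{L^2(\mathbb S^2)}$. Then $\|\Phi_k\|_{L^2(\mu)}\lesssim J_k$, and
$$\Phi_k^2\le2\|v_k(t)\|_{L^2}\|\partial_rv_k(t)\|_{L^2}\lesssim2^{-k}J_k^2 .$$
The $J$-method for $(L^2,L^\infty)_{1-2/q,\,q}=L^q$ gives
$$\Big\|\sum_k\Phi_k\Big\|_{L^q(\mu)}\lesssim\big\|2^{-k(1/2-1/q)}J_k\big\|_{\ell^q},\tag{4.5}$$
with a constant independent of $\mu$.

**The commutator.** By (4.2) and (4.3), the solutions with sources $1_{A_k}\mathcal C$ satisfy (4.4) with $J_k=2^{k\kappa}\|G\|_{N_1}$. This is summable in (4.5) if $\kappa<1/2-1/q$. The part of $\zeta\Omega^\alpha G$ in $r<R_1$ gives a single term, with $k=0$ and $J_0=\|G\|_{N_1}$.

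**The main source.** Let $\Pi_k$ be the Littlewood–Paley projection to spatial frequency $2^{-k}$. For a density $f$ on a sphere of radius $r$,
$$\|\Pi_k(f\,dS)\|_{L^2}\lesssim2^{-3k/2}\|f\|_{L^1(dS)},\qquad \|\Pi_k(f\,dS)\|_{L^2}\lesssim2^{-k/2}\|f\|_{L^2(dS)}.$$
The first bound is Minkowski's inequality, and the second follows from Schur's test. Interpolation gives the bound $2^{-5k/6}\|f\|_{L^{3/2}(dS)}$. Thus
$$\|\Pi_k(f\,dS)\|_{L^2}\lesssim2^{-k/2}\min\big((2^{-k}r)^{1/3},\,2^{-k}r\big)\,\|rf\|_{L^{3/2}(\mathbb S^2)}.$$
Integrate this in $r$ and $t$, and put $v_{jk}=\tilde P^{-1}\Pi_k(1_{A_j}\Omega^\alpha G)$. By (4.2) and (4.3), $v_{jk}$ satisfies (4.4) with a constant $J_{jk}$ given by
$$2^{-k(1/2-1/q)}J_{jk}=e_{j-k}\,2^{j/q}\beta_j[G],\qquad e_l=2^{-l/q}\min(2^{l/3},2^l).$$
Since $1/3<1/q<1$, the sequence $e_l$ decays exponentially in both directions. Apply (4.5) to $v_k=\sum_jv_{jk}$. Young's convolution inequality then proves (a).

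**Cancellation.** For (b), we only need to improve the bound for the functions $v_{jk}$ that come from $G''$. The terms with $2^{|j-k|}>\eta^{-1/2}$ gain a factor $\eta^c$ from the tails of $e_l$.

For the other terms, write $G''=\partial_t\hat G$ with $\hat G$ supported in $|\tau|\le2\eta r$. Then $\beta_j[\hat G]\lesssim\eta2^j\beta_j[G'']$. Since $\tilde g$ is stationary,
$$v_{jk}=\partial_t\tilde P^{-1}\Pi_k(1_{A_j}\Omega^\alpha\hat G).$$
Hence (4.2) gives $\|v_{jk}\|_{\mathcal L}\lesssim\eta2^{j-k}J_{jk}\le\eta^{1/2}J_{jk}$. We may therefore apply (4.5) with the measure $\eta^{-1}\mu$, which gains a factor $\eta^{1/q}$. ∎

### 4.3. Nonlinear estimates and existence

Define $\tilde a_j$ like $a_j$, with $L^p(dr)$ in place of $L^q(dr)$, and put $\tilde a_{j_0}=a_{j_0}$. For a time interval $I$, which we usually suppress, let
$$\alpha_j[u;I]=2^{-j/p}\|\tilde a_j[u]\|_{L^p(I)} .$$
The Sobolev inequality on unit intervals gives $\sup_{A_j}[u]\lesssim\min(a_j,\tilde a_j)$ for $j>j_0$.

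On $\mathbb S^2$, the space $H^1$ embeds in every $L^l$ with $l<\infty$, and $H^{1/4}\subset L^{8/3}$. Also,
$$\|\Omega(ru)\|_{H^{1/4}}\lesssim[u]^{3/4}\big([u]+r[\partial u]\big)^{1/4}.$$
It follows that
$$\|r|u|^p\|_{W^{1,3/2}(\mathbb S^2)}\lesssim r^{1-p}[u]^p,\qquad \|rZ^{\le1}|u|^p\|_{L^2(\mathbb S^2)}\lesssim r^{5/4-p}[u]^{p-1}\big([u]+[\partial u]\big).$$
In the near region, Hölder's inequality gives $\|Z^{\le1}|u|^p\|_{L^2}\lesssim a_{j_0}^p$. Since $9/4<q=2+1/q$, we conclude that
$$\||u|^p\|_{N_1}\lesssim\sup_j2^{j(q-p)}\alpha_j[u]^p,\qquad \||u|^p\|_{N_2}\lesssim\big\|2^{j(q-p)}\alpha_j[u]^p\big\|_{\ell^q}.\tag{4.6}$$

For $p=q>2$ we have the pointwise bound
$$|Z(|u+e|^p-|u|^p)|\lesssim(|u|+|e|)^{p-1}|Ze|+(|u|+|e|)^{p-2}|e|\,|Zu| .$$
The same applications of Hölder's inequality give, on any time interval,
$$\big\||u+e|^p-|u|^p\big\|_N\lesssim\big\|(\alpha_j[u]+\alpha_j[e])^{p-1}\big\|_{\ell^p}\,\|e\|_X\qquad(p=q).\tag{4.7}$$

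*Proof of Theorem 1(a) and the lower bound in (b).* Write $u=\varepsilon\phi+w$. By (3.6), $\alpha_j[\phi]\lesssim1$. By Hölder's inequality, $\alpha_j[w]\lesssim T^{(1/p-1/q)_+}\|w\|_X$. Only indices with $2^j\lesssim T$ occur. So Proposition 4.1 and (4.6) give
$$\|w\|_X\le C\big(\varepsilon^p+\|w\|_X^p\big)\qquad(p>q),$$
$$\|w\|_X\le CT^{q-p}\big(\varepsilon^p+T^{1-p/q}\|w\|_X^p\big)\qquad(p<q).$$
The norm is continuous in $T$ and is $O(\varepsilon^p)$ at $T=1$. The solution continues as long as this norm stays bounded.

For $p>q$, the continuity argument closes for all $T$. For $p<q$, it closes as long as
$$\varepsilon^{p(p-1)}\,T^{p(q-p)+1-p/q}=\varepsilon^{p(p-1)}\,T^{1+2p-p^2}$$
is small. ∎

## 5. The flow on the sphere

From now on $p=q$. Then $\sigma=3-p$ and $\sigma(p+1)=2$. The second identity makes (1.2) conformally invariant. We use it to show that the flow cannot blow up by concentrating at a point.

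**Lemma 5.1.** *Suppose $F\not\equiv0$. Then (1.2) has a maximal solution $Y\in C^1([0,s_*);C^1(\mathbb S^2))$, with $0<s_*<\infty$. The increasing function $y(s)=\int Y\,d\omega$ satisfies $\int_0^{s_*}y^p\,ds=\infty$.*

*Proof.* By (3.6), $Y(0)\in C^1$. The operator $K$ has a positive integrable kernel and commutes with rotations. It is therefore bounded on $C^1$, and (1.2) is an ODE in $C^1$.

The function $V=KY$ is strictly positive and solves $V_s=K(V^p)$. Comparison with constant solutions gives $s_*<\infty$. By Gronwall's inequality, $\|Y\|_{C^1}$ stays bounded as long as $\max V$ does. Hence $\max V\to\infty$ as $s\to s_*$.

We claim that
$$\max V(s)\le C\min V(s)\qquad\text{for }0\le s<s_* .\tag{5.1}$$
Granting this, $y=c\int V\,d\omega$ tends to infinity, and $y'=\int V^p\,d\omega\lesssim y^p$. The lemma follows.

To prove (5.1), use a stereographic coordinate $x\in\mathbb R^2$, and put $v=(2/(1+|x|^2))^\sigma V$. Since $\sigma(p+1)=2$,
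$$v_s(x)=c\int_{\mathbb R^2}|x-z|^{-2\sigma}v(z)^p\,dz .$$
Let $x^*$ be the image of $x$ under inversion in the circle $|x-x_0|=\lambda$, and put $v^*(x)=(\lambda/|x-x_0|)^{2\sigma}v(x^*)$. A change of variables gives, for $|x-x_0|\ge\lambda$,
$$(v-v^*)_s(x)=c\int_{|z-x_0|\ge\lambda}\Big(|x-z|^{-2\sigma}-\Big(\frac{|x-x_0|\,|x^*-z|}\lambda\Big)^{-2\sigma}\Big)\big(v^p-v^{*p}\big)(z)\,dz .$$
The kernel is nonnegative. So the property "$v\ge v^*$ outside the circle" is preserved by Picard iteration, and hence by the flow.

This property holds at $s=0$ for all $|x_0|\le2$ and $\lambda\le\lambda_0$, if $\lambda_0$ is small. Indeed, $v$ is positive and $C^1$, so $\varrho^\sigma v(x_0+\varrho\theta)$ increases in $\varrho$ on a uniform interval $(0,\varrho_0]$. This gives the property for $\lambda\le|x-x_0|\le\varrho_0$. For $|x-x_0|\ge\varrho_0$ we have $|x-x_0|^{2\sigma}v\ge c$, whereas $|x-x_0|^{2\sigma}v^*\le C\lambda^{2\sigma}$.

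Now let $x,z$ lie in the closed unit disc, with $|x-z|\le\lambda_0/2$. Take $x_0=2z-x$ and $\lambda=\sqrt2\,|x-z|$. Then $x^*=z$, so $v(s,x)\ge2^{-\sigma}v(s,z)$ for all $s$. Chaining these inequalities over two closed hemispheres proves (5.1). ∎

## 6. Proof of Theorem 1(c)

Put $\Lambda=\varepsilon^{-p(p-1)}$, so that $\varepsilon^p\Lambda^{1/p}=\varepsilon$. Fix $s_1\in(s_*/2,s_*)$ and let $T=e^{s_1\Lambda}$.

We use a small parameter $\eta$, and take $\varepsilon$ small depending on $\eta$. The symbol $o(1)$ denotes an error whose uniform bound tends to $0$ when first $\varepsilon\to0$ and then $\eta\to0$. In §§6.1–6.3 constants may depend on $s_1$. They depend on $\eta$ only where this is indicated.

### 6.1. An approximate solution

Choose a smooth $\tilde Y(s,\omega)$, with bounded derivatives, such that $\|\tilde Y(s)-Y(s)\|_{C^1}\le\eta$ for $s\le(s_1+s_*)/2$. Fix $0\le\vartheta\in C_c^\infty(1,2)$ with integral $1$, and write $\vartheta_\lambda=\lambda^{-1}\vartheta(\cdot/\lambda)$. With $\zeta$ as in §4, put
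$$S=\zeta(r)\,r^{-p}\,\tilde Y(\Lambda^{-1}\log r,\omega)\,\vartheta_{\eta r}(\tau).$$
Let $P_0$ be the flat wave operator in the coordinates $(\tau+r,x)$, and let $U$ be the forward solution of $P_0U=S$. Our approximate solution is
$$u_a=\varepsilon\phi+\varepsilon^p\zeta U .$$

A dyadic partition in $r$ writes $S=\sum_k2^{-k(p+1)}S_k(2^{-k}\cdot)$. For fixed $\eta$, the $S_k$ are bounded in $C^\infty$ and supported in $\frac12\le r\le2$, $\frac\eta2\le\tau\le4\eta$. Correspondingly,
$$U=\sum_k2^{-k(1+1/p)}U_k(2^{-k}\cdot),\qquad P_0U_k=S_k .$$
By Kirchhoff's formula, the $U_k$ are uniformly smooth and supported in $\eta/2\le\tau\le5$. Moreover $rU_k$ is uniformly smooth in $(\tau,1/r,\omega)$ for $r\ge4$. Let $D=(r\partial_r,\Omega)$, taken at fixed $\tau$. It follows that
$$|\partial_\tau^iD^\alpha U|\le C_\eta\langle\tau\rangle^{-1/p-i}(r+\langle\tau\rangle)^{-1},\qquad U=0\ \text{ for }\tau\le0 .\tag{6.1}$$

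It also follows that, for $1\le\tau\le r$,
$$rU=F_U+O_\eta(\tau^{1-1/p}/r)\quad\text{in }C^1(\mathbb S^2),$$
where
$$F_U(\tau,\omega)=\frac1{4\pi}\iint S\big(\tau-r'(1-\omega\cdot\omega'),\,r',\,\omega'\big)\,r'^2\,dr'\,d\omega' .$$
Substitute $r'=\tau/(1-\omega\cdot\omega'+\eta\xi)$. For large $\tau$ this gives
$$F_U=\frac{\tau^{-1/p}}{4\pi}\iint\frac{\tilde Y(\Lambda^{-1}\log r',\omega')}{(1-\omega\cdot\omega'+\eta\xi)^{3-p}}\,\vartheta(\xi)\,d\xi\,d\omega' .$$
Here $\log r'=\log\tau+O_\eta(1)$. As $\eta\to0$, the rotation-invariant kernels converge in $L^1$ to the kernel of $K$. Hence, with $V=KY$,
$$\tau^{1/p}\,rU=V(\Lambda^{-1}\log\tau)+o(1)+O_\eta(\tau/r)\quad\text{in }C^1(\mathbb S^2),\qquad\Lambda\le\tau\le r\le4T.\tag{6.2}$$

For $R_1\le r\le4T$, put $W=ru_a/\varepsilon=r\phi+\Lambda^{-1/p}rU$. We measure it in $L^p(d\tau;C^1(\mathbb S^2))$.

- By (3.6), $r\phi$ is bounded in this norm and tends to $F$ as $r\to\infty$. Its restriction to $\tau\ge\Lambda$ is $o(1)$.
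- By (6.1), $\Lambda^{-1/p}rU$ is $o(1)$ on $\tau\le\Lambda$ and on $\tau\ge\eta r$.
- By (6.2), on $\Lambda\le\tau\le\eta r$ it equals $(\Lambda\tau)^{-1/p}V(\Lambda^{-1}\log\tau)$, up to $o(1)$ in this norm.

In particular $\|W\|_{L^p_\tau C^1_\omega}\le C$. The derivative terms in $a_j$ are bounded directly by (3.6) and (6.1). Therefore
$$\alpha_j[u_a;[0,\infty)]\le C\varepsilon\qquad\text{for }2^j\lesssim T.\tag{6.3}$$

Since $p\ge2$, the map $W\mapsto\int|W|^p\,d\tau$ is Lipschitz from bounded subsets of $L^p_\tau C^1_\omega$ into $C^1$. So for $\Lambda^2\le r\le4T$ and $s=\Lambda^{-1}\log r$ we have, in $C^1(\mathbb S^2)$,
$$\int_{\tau\le\eta r}|W|^p\,d\tau=\int|F|^p\,d\tau+\int_0^sV^p\,ds'+o(1)=Y(s)+o(1).\tag{6.4}$$
The last equality is the flow (1.2). For the same $r$ we also have $\int_{\tau\ge\eta r}\|W\|_{C^1}^p\,d\tau=o(1)$.

### 6.2. The residual

We claim that, on $[0,T]$,
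$$e_0:=P^{-1}\big(|u_a|^p-Pu_a\big)\quad\text{satisfies}\quad\|e_0\|_X=o(1)\,\varepsilon .\tag{6.5}$$

**The geometric error.** Write $Pu_a=\varepsilon^p(S+\mathcal E)$. In the coordinates $(\tau+r,x)$ we have $g-g_{\rm Mink}\in\mathcal S^{-1}$ and $\langle d\tau,d\tau\rangle\in\mathcal S^{-2}$. Consequently
$$P-P_0=\mathcal S^{-2}\,\partial_\tau^2+\mathcal S^{-2}\,\partial_\tau D^{\le1}+\mathcal S^{-3}D^{\le2}.$$
With (6.1), this gives $|Z^{\le1}\mathcal E|\le C_\eta r^{-3}\langle\tau\rangle^{-1-1/p}$, including the terms that come from $\zeta$. Hence $\|\mathcal E\|_N\le C_\eta$, and $\varepsilon^p\mathcal E$ contributes $O_\eta(\varepsilon^p)$ to (6.5).

**The nonlinear error.** Let $G=\chi_{2T}\,(|u_a|^p-\varepsilon^pS)$, defined for all $t\ge0$. The cutoff has no effect for $t\le T$. By (4.6) and (6.3), $\|G\|_{N_1}\le C_\eta\varepsilon^p$. Define
$$G''=1_{r\ge\Lambda^2}\,\chi_{2T}\,\varepsilon^pr^{-p}\Big(1_{\tau\le\eta r}|W|^p-\vartheta_{\eta r}(\tau)\int_{\tau'\le\eta r}|W|^p\,d\tau'\Big),\qquad G'=G-G''.$$
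Then $G''$ satisfies the hypotheses of Proposition 4.1(b), and $2^{j/p}\beta_j[G'']\le C\varepsilon^p$.

For $r\ge\Lambda^2$,
$$G'=\chi_{2T}\,\varepsilon^pr^{-p}\Big(1_{\tau>\eta r}|W|^p+\vartheta_{\eta r}(\tau)\Big(\int_{\tau'\le\eta r}|W|^p\,d\tau'-\tilde Y\Big)\Big).$$
By (6.4), $2^{j/p}\beta_j[G']=o(1)\,\varepsilon^p$ when $2^j\ge\Lambda^2$. For the remaining $O(\log\Lambda)$ indices this quantity is at most $C\varepsilon^p$.

There are $O(\Lambda)$ indices in all, and $\varepsilon^p\Lambda^{1/p}=\varepsilon$. Thus $\|G''\|_{N_2}\le C\varepsilon$ and $\|G'\|_{N_2}=o(1)\,\varepsilon$. Proposition 4.1(b) now proves (6.5).

### 6.3. Stability and the lower bound

The difference $e=u-u_a$ has zero data and satisfies
$$e=e_0+P^{-1}\big(|u_a+e|^p-|u_a|^p\big).$$
Let $J$ be a large integer. Divide $[0,T]$ into intervals $I_1,\dots,I_J$ with right endpoints $T_i=T^{i/J}$. On $I_i$ there are three kinds of indices $j$.

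- If $2^j\ge CT_i$, then $\alpha_j[u_a;I_i]=0$.
- If $i\ge2$ and $2^j\le T_{i-1}/C$, then $\tau\ge\max(r,T_{i-1}/2)$ on $I_i\times A_j$. So (3.6) and (6.1) give $\alpha_j[u_a;I_i]=o(1)\,\varepsilon$.
- The remaining $O(\Lambda/J)$ indices obey (6.3).

Therefore
$$\big\|\alpha_j[u_a;I_i]^{p-1}\big\|_{\ell^p}\le CJ^{-1/p}+o(1).$$

Suppose that $u$ exists on $[0,T']$, where $1\le T'\le T$, and that $\|e\|_X\le\theta\varepsilon$ there. Then $\|\alpha_j[e]^{p-1}\|_{\ell^p}\le C\theta^{p-1}$. Let $x_i$ be the $X$ norm of $e$ on $[0,\min(T_i,T')]$. Proposition 4.1(a) and (4.7) give
$$x_i\le\|e_0\|_X+C\big(J^{-1/p}+\theta^{p-1}+o(1)\big)\sum_{l\le i}x_l .$$
Fix $J$ large and $\theta$ small, independently of $\eta$ and $\varepsilon$, so that the coefficient is at most $1/2$. Then $x_i\le2^i\|e_0\|_X=o(1)\,\varepsilon$, which improves the assumption.

By continuity, $u$ exists on $[0,T]$, and
$$\|u-u_a\|_X=o(1)\,\varepsilon .\tag{6.6}$$
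Since $s_1<s_*$ was arbitrary,
$$\liminf_{\varepsilon\to0}\Lambda^{-1}\log T_\varepsilon\ge s_* .$$

### 6.4. The upper bound

In this subsection, $c$ and $C$ do not depend on $s_1$.

Let $\Lambda^2\le2^j\le T/10$. The region $D_{2^j}$ of §3 lies in $\{t\le T\}$ and contains $A_j\cap\{-B\le\tau\le\eta r\}$. Since $\sigma=3-p$,
$$m_j\ge c\,2^{-j}\int_{2^j}^{2^{j+1}}\!\!\int_{\tau\le\eta r}\int_{\mathbb S^2}|ru|^p\,d\omega\,d\tau\,dr .$$
By (6.4) and (6.6), once $\eta$ and then $\varepsilon$ are small,
$$m_j\ge c\,\varepsilon^p\,y(\Lambda^{-1}j\log2).$$

Insert this in (3.2), keeping only the terms with $j\log2\ge s_*\Lambda/2$. For these, $j^{-1/(p-1)}\le C\varepsilon^p$. Since $\varepsilon^{p^2}\Lambda=\varepsilon^p$, every scale with $T\le2^k\le cT_\varepsilon$ satisfies
$$m_k\ge A(s_1)\,\varepsilon^p,\qquad A(s_1)=c\int_{s_*/2}^{s_1}\big(y(s)-C\big)_+^p\,ds .$$
By Lemma 5.1, $A(s_1)\to\infty$ as $s_1\to s_*$. Corollary 3.3 gives
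$$\limsup_{\varepsilon\to0}\Lambda^{-1}\log T_\varepsilon\le s_1+C\,A(s_1)^{1-p}.$$
Letting $s_1\to s_*$ completes the proof of Theorem 1. ∎
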